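\documentclass[11pt,leqno]{amsart}

\usepackage{amsfonts,amssymb,amsmath}
\usepackage[margin=1in]{geometry}
\usepackage[bookmarks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\sN}{\mathcal{N}}
\newcommand{\sO}{\mathcal{O}}
\newcommand{\sV}{\mathcal{V}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fu}{\mathfrak{u}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\Supp}{\operatorname{Supp}}
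\newcommand{\opH}{\operatorname{H}}
\newcommand{\pd}{\operatorname{pd}}
\newcommand{\Uzg}{U_\zeta(\g)}
\newcommand{\uzg}{u_\zeta(\g)}
\newcommand{\ug}{u(\g)}
\newcommand{\hA}{\widehat{A}}
\newcommand{\hZ}{\widehat{Z}}
\newcommand{\hfm}{\widehat{\fm}}
\newcommand{\Yb}{\overline{Y}}
\newcommand{\ip}[1]{\langle #1 \rangle}
\newcommand{\abs}[1]{\left| #1 \right|}

\begin{document}
\title[Singular hypersurfaces and support varieties]{Singular hypersurfaces and support varieties of irreducible modules for quantum groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 17B37, 17B55; Secondary 17B50, 20G10}

\begin{abstract}
Drupieski, Nakano and Parshall showed that the support variety of an irreducible module for the small quantum group $\uzg$ is the closure of a Richardson orbit determined by the highest weight. Their proof rests on the Lusztig character formula and on the positivity of parabolic Kazhdan--Lusztig polynomials. This note gives a short proof that uses neither. The required lower bound comes from a single central element of the De Concini--Kac algebra, whose Harish-Chandra projection vanishes to second order at the highest weight. The same argument determines the support varieties of the irreducible modules for the first Frobenius kernel $G_1$ in every good characteristic, with no hypothesis on their characters.
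\end{abstract}

\maketitle

\section{Introduction} \label{section:introduction}

Let $\g$ be a complex simple Lie algebra, and let $\zeta$ be a root of unity whose order $\ell$ is odd, exceeds the Coxeter number, and is divisible by no bad prime. By a theorem of Ginzburg and Kumar \cite{GK}, the even cohomology ring of the small quantum group $\uzg$ is the ring of functions on the nilpotent cone $\sN \subset \g$. Each finite-dimensional $\uzg$-module $M$ therefore has a support variety $\sV_{\uzg}(M) \subseteq \sN$, namely the support of the $\C[\sN]$-module $\Ext^\bullet_{\uzg}(M,M)$.

For a dominant weight $\lambda$, the roots $\alpha$ with $\ip{\lambda+\rho,\alpha^\vee} \in \ell\Z$ form a subsystem $\Phi_\lambda$ that is conjugate to a standard parabolic subsystem $\Phi_J$. Ostrik \cite{Ost} proved that every module in the linkage class of $\lambda$ is supported in the Richardson orbit closure $G \cdot \fu_J$, and that the Weyl modules attain this bound; see also \cite{BNPP}. Drupieski, Nakano and Parshall \cite[Theorem 3.3]{DNP} then proved that the irreducible modules attain it as well:
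\begin{equation} \label{eq:main}
\sV_{\uzg}(L_\zeta(\lambda)) = G \cdot \fu_J .
\end{equation}
Given Ostrik's inclusion, what must be shown is that the left side has dimension at least $\abs{\Phi \setminus \Phi_\lambda}$. In \cite{DNP} this is deduced from the order of vanishing at $\zeta$ of the generic dimension of $L_\zeta(\lambda)$. That order is computed with the Lusztig character formula, and cancellation is excluded by the positivity theorem of Kashiwara and Tanisaki for parabolic Kazhdan--Lusztig polynomials. We know of no other proof of \eqref{eq:main} for all weights.

The proof given here uses only one fact about the character of $L = L_\zeta(\lambda)$: the highest weight occurs once. It has three steps. First, in the De Concini--Kac algebra $A$ we add an element $g$ of the $\ell$-center to an element $z$ of the Harish-Chandra center, chosen so that their differentials cancel at the highest weight. Serre's criterion for regularity then forces $L$ to have infinite projective dimension over the hypersurface $A/(z+g)$. Second, the quantum coadjoint action fixes $z$ and $L$, but moves $g$ in $\abs{\Phi\setminus\Phi_\lambda}$ independent directions. Third, by Krull's principal ideal theorem, the dimension of such a family of hypersurfaces bounds that of the support variety from below. Section \ref{section:hypersurfaces} contains the homological lemmas, with proofs, and Section \ref{section:quantum} contains the proof of \eqref{eq:main}. As in \cite{DNP}, we take Ostrik's inclusion as known. The other results quoted are standard facts about quantum groups at roots of unity. Besides Kazhdan--Lusztig theory, the argument dispenses with the generic dimension, the complexity estimate of \cite[\S3]{NPV}, and the passage to a Borel subalgebra through Spaltenstein's theorem.

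Section \ref{section:modular} treats a simple algebraic group in characteristic $p$. The analogue of \eqref{eq:main} was obtained in \cite[\S4]{DNP} for $p \geq h$, under the hypothesis that the modular Lusztig character formula holds for all restricted weights. Williamson \cite{W} has since shown that this hypothesis can fail for primes much larger than $h$. Our argument gives the result for all good primes, without the hypothesis.

Several ingredients come from earlier work. The idea of detecting supports by infinite projective dimension over hypersurfaces is due to Avramov \cite{Av} and Avramov--Buchweitz \cite{AB} in commutative algebra. Negron and Pevtsova \cite{NP} developed it for small quantum groups and restricted enveloping algebras, with equations taken from the $\ell$-center or the $p$-center. The point of the present note is to let the equation involve the Harish-Chandra center too. Lemma \ref{lem:shamash} is the construction of Shamash \cite{Sh} and Eisenbud \cite[\S7]{E}, the proof of Lemma \ref{lem:singular} is in the spirit of Casselman--Osborne \cite{CO}, and the quantum coadjoint action is that of \cite{DK,DKP}. Regular and subregular weights were treated before \cite{DNP} by Parshall and Wang \cite{PW}. Also for regular weights, Gruber \cite{Gr} has proved a related statement without a character formula: the minimal tilting complex of an irreducible module has a non-negligible term.

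\bigskip

\begin{center} {\bf Notation and standing assumptions} \end{center}

\begin{enumerate}
\item $\Phi \supset \Phi^+ \supset \Pi$, $W$, $h$: the roots, positive roots, simple roots, Weyl group and Coxeter number of $\g$.

\item $\E$, $\ip{\cdot,\cdot}$: the real span of $\Phi$ and its inner product, with $\ip{\alpha,\alpha}=2$ for short roots; $\alpha^\vee = 2\alpha/\ip{\alpha,\alpha}$.

\item $Q \subseteq X$, $X^+$, $\rho$: the root and weight lattices, the dominant weights, and half the sum of the positive roots.

\item $\Phi_\lambda = \{\alpha \in \Phi : \ip{\lambda+\rho,\alpha^\vee} \in \ell\Z\}$ for $\lambda \in X$, and $\Phi_J = \Phi \cap \Z J$ for $J \subseteq \Pi$.

\item $G$, $P_J$, $\fu_J$: the simply-connected group with Lie algebra $\g$, the standard parabolic subgroup attached to $J$, and the Lie algebra of its unipotent radical. As the image of $G \times^{P_J} \fu_J$ under a proper map, $G \cdot \fu_J$ is closed and irreducible, of dimension at most $\abs{\Phi\setminus\Phi_J}$.

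\item $\Uzg \supset \uzg$, $L_\zeta(\lambda)$: Lusztig's quantum group, the small quantum group (of dimension $\ell^{\dim \g}$), and the irreducible type 1 $\Uzg$-module of highest weight $\lambda \in X^+$.

\item $\fn_t$: the maximal ideal of a point $t$ of an affine variety.

\item $r(V^\bullet)$: the rate of growth of a graded vector space, i.e., the least integer $c \geq 0$ with $\dim V^i = O(i^{c-1})$. For a finitely generated graded module over a finitely generated, connected graded commutative algebra, this is the dimension of the support.
\end{enumerate}

\medskip

In the quantum case, \emph{$\ell$ is odd, greater than $h$, and prime to the bad primes of $\Phi$}, exactly as in \cite{DNP}. In particular, $\ell$ is prime to $\ip{\alpha,\alpha}$ for every root $\alpha$.

\section{Cutting by a central element} \label{section:hypersurfaces}

Let $k$ be an algebraically closed field. We begin with a fact about invariants.

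\begin{lem} \label{lem:invariants}
Let a finite group $W$ act on an affine variety $\Sigma$, and let $W_t$ be the stabilizer of $t \in \Sigma$. For each $\psi \in k[\Sigma]^{W_t}$ there exists $\varphi \in k[\Sigma]^W$ with $\varphi - \psi \in \fn_t^2$.
\end{lem}

\begin{proof}
By the Chinese remainder theorem there is a function $e \in 1+\fn_t^2$ that lies in $\fn_{t'}^2$ for all other points $t'$ of the orbit $Wt$. Replacing $e$ by the product of its $W_t$-translates, we may assume that $W_t$ fixes $e$. Take $\varphi = \sum_{x \in W/W_t} x(e\psi)$.
\end{proof}

Now fix a $k$-algebra $A$ and a left $A$-module $L$ with the following properties.

\begin{enumerate}
\item[(A1)] $A$ is a domain of finite global dimension. It is free of finite rank over a central subalgebra $Z$, which is the coordinate ring of a smooth affine variety.

\item[(A2)] $A$ is $\Z$-graded, and multiplication gives $A = A^- \otimes A^0 \otimes A^+$ for graded subalgebras $A^0$ and $A^\pm = k \oplus I^\pm$. Here $I^-$, $A^0$, $I^+$ lie in negative, zero and positive degrees, respectively, $A^0I^- \subseteq I^-A^0$, and $A^0 = k[\Sigma]$ for a smooth irreducible affine variety $\Sigma$.

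\item[(A3)] $L$ is irreducible, finite-dimensional and graded, with $L_i = 0$ for $i>0$ and $\dim L_0 = 1$.
\end{enumerate}

Let $\tau \in \Sigma$ be the point through which $A^0$ acts on $L_0$, and let $\pi : A \to A^0$ be the Harish-Chandra projection, with kernel $I^-A + AI^+$. If $f \in A$ has degree zero, then
\begin{equation} \label{eq:HC}
f \in \pi(f) + I^-A^0I^+ .
\end{equation}
If $f$ is also central, it therefore acts on $L$ by the scalar $\pi(f)(\tau)$.

Let $\fm$ be the maximal ideal of $Z$ that annihilates $L$, and denote $\fm$-adic completion by a hat. For a central element $z \in A$ with $zL=0$, put
\[
Y(z) = \{ g \in \hfm : z+g \text{ is not a zero divisor in } \hA, \text{ and } \pd_{\hA/(z+g)} L = \infty \}.
\]
Let $\Yb(z)$ be the Zariski closure of the image of $Y(z)$ in the vector space $\fm/\fm^2$. Call an automorphism of $\hA$ \emph{admissible} if it fixes $z$, preserves $\hfm$, and twists $L$ into an isomorphic module. By transport of structure, admissible automorphisms preserve $Y(z)$.

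The next lemma produces an element of $Y(z)$.

\begin{lem} \label{lem:singular}
Let $z \in A$ be central and let $g \in \fm$, both of degree zero. If $0 \neq \pi(z+g) \in \fn_\tau^2$, then $zL=0$ and $g \in Y(z)$.
\end{lem}

\begin{proof}
Put $f = z+g$ and $A' = A^0/(\pi(f))$. Both $f$ and $g$ annihilate $L$, so $z$ does. Since $A$ is a domain and completion is flat, $f$ is not a zero divisor in $A$ or in $\hA$.

The sequence $0 \to A \xrightarrow{f} A \to A/(f) \to 0$ is a free resolution of $A/(f)$ over $A^-$. By \eqref{eq:HC}, $f$ acts on $A/I^-A \cong A^0 \otimes A^+$ as left multiplication by $\pi(f)$, which is injective with cokernel $A' \otimes A^+$. Hence, for every projective $A/(f)$-module $F$, the groups $\Tor_i^{A^-}(k,F)$ vanish for $i>0$, and $F/I^-F$ is a projective $A'$-module.

Suppose that $\pd_{A/(f)} L < \infty$. Truncating a graded free resolution, we get a finite graded resolution $F_\bullet \to L$ by projective $A/(f)$-modules. Then $F_\bullet/I^-F_\bullet$ is a finite complex of graded projective $A'$-modules, with homology $\Tor_\bullet^{A^-}(k,L)$. By the bar resolution, $\Tor_i^{A^-}(k,L)$ is a subquotient of $(I^-)^{\otimes i} \otimes L$, so it lies in negative degrees when $i>0$. The degree zero part of $F_\bullet/I^-F_\bullet$ is therefore a finite projective resolution of $L_0 \cong A^0/\fn_\tau$ over $A'$. By Serre's theorem, $A'$ is regular at $\tau$. This contradicts $0 \neq \pi(f) \in \fn_\tau^2$. Thus $\pd_{A/(f)}L = \infty$.

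Finally, for a finitely generated $A/(f)$-module $N$, the group $\Ext^i_{A/(f)}(L,N)$ is annihilated by $\fm$, so it equals its completion $\Ext^i_{\hA/(f)}(L,\widehat N)$. Hence $\pd_{\hA/(f)}L = \infty$ as well.
\end{proof}

To compare different hypersurfaces we use the higher homotopies of Shamash and Eisenbud. The usual references assume that the ring is commutative, so we include the proof.

\begin{lem} \label{lem:shamash}
Let $B$ be a $k$-algebra, let $(P,d)$ be a finite projective resolution of a $B$-module $M$, and let $y_1,\ldots,y_n$ be central elements of $B$ that annihilate $M$.
\begin{enumerate}
\item[(a)] There is a polynomial $D = \sum_{a \in \N^n} x^a D_a \in \End_B(P)[x_1,\ldots,x_n]$ such that $D_0 = d$, each $D_a$ has homological degree $2\abs{a}-1$, and $D^2 = \sum_i x_iy_i$.
\item[(b)] Suppose that $y_1,\ldots,y_n$ is a regular sequence, and let $N$ be a module for $B' = B/(y_1,\ldots,y_n)$. For any $D$ as in \textup{(a)}, $\Ext^\bullet_{B'}(M,N)$ is the cohomology of $k[x_1,\ldots,x_n] \otimes \Hom_B(P,N)$, where $\deg x_i = 2$ and the differential is composition with $D$.
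\end{enumerate}
\end{lem}

\begin{proof}
(a) Start with $D=d$, and suppose inductively that $\Theta = D^2 - \sum x_iy_i$ has no terms of degree less than $m$ in the $x_i$, where $m \geq 1$. Since $\Theta$ commutes with $D$, each coefficient $\Theta_a$ with $\abs{a}=m$ commutes with $d$. This chain map is null-homotopic: if $m=1$ it induces zero on $M$, and if $m>1$ it raises homological degree. Write $\Theta_a = -(dD_a + D_ad)$ and add $\sum_{\abs{a}=m} x^aD_a$ to $D$. This removes the terms of degree $m$ from $\Theta$. The process stops because $P$ is bounded.

(b) Let $\Gamma_j$ be the graded dual of $k[x_1,\ldots,x_j]$, with $x_i$ acting as zero for $i>j$. Then $F^{(j)} = \Gamma_j \otimes P/(y_1,\ldots,y_j)P$ is a complex under $D$, and its zeroth homology is $M$. We show by induction on $j$ that it has no other homology. The case $j=0$ is clear.

On $F = \Gamma_j \otimes P/(y_1,\ldots,y_{j-1})P$, we have $D^2 = x_jy_j$, the map $y_j$ is injective, and $x_j$ is surjective with kernel $F^{(j-1)}$. Let $v \in F$ represent a cycle of positive degree in $F^{(j)} = F/y_jF$, so that $Dv = y_jv'$ for some $v'$. Applying $D$ and cancelling $y_j$ gives $x_jv = Dv'$. Choose a homogeneous $v''$ with $x_jv'' = v'$. Then $v - Dv''$ is annihilated by $x_j$ and by $D$, so it is a boundary in $F^{(j-1)}$. Hence $v \in DF$.

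Thus $F^{(n)}$ is a projective resolution of $M$ over $B'$. Now apply $\Hom_{B'}(-,N)$.
\end{proof}

\begin{thm} \label{thm:bound}
Let $z \in A$ be central with $zL=0$, and let $N$ be the direct sum of the irreducible $A/(\fm,z)$-modules, one from each isomorphism class. Then
\[
r\bigl(\Ext^\bullet_{A/\fm A}(L,N)\bigr) \geq \dim \Yb(z).
\]
\end{thm}

\begin{proof}
Write $\hZ = k[[y_1,\ldots,y_n]]$ and put $y_0 = z$. By (A1), the sequence $y_1,\ldots,y_n$ is regular in $\hA$, and $L$ has a finite resolution $P$ by finitely generated projective $\hA$-modules, obtained by completing one over $A$. Choose $D(x_0,\ldots,x_n)$ for $y_0,\ldots,y_n$ as in Lemma \ref{lem:shamash}(a). Since every $y_i$ annihilates $N$, composition with $D$ is a differential on
\[
C = S \otimes \Hom_{\hA}(P,N), \qquad S = k[x_0,\ldots,x_n].
\]
This is a free graded $S$-module of finite rank. If a linear form $x \in S$ acts injectively on a quotient complex $C'$ of $C$, then, ignoring shifts, we have an exact sequence of $S$-modules
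\begin{equation} \label{eq:les}
0 \to \opH(C')/x\opH(C') \to \opH(C'/xC') \to \opH(C').
\end{equation}

Let $g = \sum_{i \geq 1} g_iy_i \in Y(z)$, with $g_i \in \hZ$. The constant terms $c_i$ of the $g_i$ are the coordinates of $g$ in $\fm/\fm^2$, and $g_i$ acts on $N$ as $c_i$. The polynomial $D(x_0,g_1x_0,\ldots,g_nx_0)$ satisfies the conditions of Lemma \ref{lem:shamash}(a) for the single element $z+g$. Hence, by part (b),
\[
\Ext^\bullet_{\hA/(z+g)}(L,N) \cong \opH\bigl(C/(x_1-c_1x_0,\ldots,x_n-c_nx_0)C\bigr).
\]
The algebra $\hA/(z+g)$ is finite over the complete local ring $\hZ$. So $L$ has a minimal projective resolution over it, and its irreducible modules, being annihilated by $\fm$, are the summands of $N$. As the resolution is infinite, the left side is infinite-dimensional. The right side is finitely generated over $k[x_0]$, so its support is the whole line through $(1,c_1,\ldots,c_n)$. Applying \eqref{eq:les} $n$ times, we see that this line lies in $\Supp \opH(C)$.

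Thus $\Supp \opH(C)$ contains the cone over $\{1\} \times \Yb(z)$, and has dimension at least $\dim\Yb(z)+1$. By Krull's theorem, the graded module $\opH(C)/x_0\opH(C)$ has dimension at least $\dim \Yb(z)$. By \eqref{eq:les} it embeds in $\opH(C/x_0C)$, which is $\Ext^\bullet_{A/\fm A}(L,N)$ by Lemma \ref{lem:shamash}(b).
\end{proof}

\section{Irreducible modules for the small quantum group} \label{section:quantum}

Let $\sO$ be the localization of $\C[q]$ at $(q-\zeta)$, and let $A_\sO$ be the De Concini--Kac form over $\sO$ of the simply-connected quantized enveloping algebra. It is generated by elements $K_\mu$ ($\mu \in X$) and Lusztig's root vectors $E_\alpha$ ($\alpha \in \Phi$), where we write $E_{-\alpha}$ for $F_\alpha$. They satisfy $K_\mu E_\alpha = q^{\ip{\mu,\alpha}}E_\alpha K_\mu$. Put $A = A_\sO/(q-\zeta)$, graded by the height function on $Q$. The span $A^0$ of the $K_\mu$ is the coordinate ring of the torus $T = \Hom(X,\C^\times)$. Let $\zeta^{2\rho} \in T$ be the point $\mu \mapsto \zeta^{\ip{2\rho,\mu}}$. We use the following facts from \cite{DK,DKP}, for which \cite{DP} is a general reference.

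\begin{enumerate}
\item[(Q1)] $A_\sO$ has a PBW basis over $\sO$, which gives a decomposition of $A$ as in (A2), with $\Sigma = T$. The algebra $A$ is a domain of finite global dimension. (Both properties come from the De Concini--Kac filtration; see also \cite[\S2]{BG}.)

\item[(Q2)] The elements $E_\alpha^\ell$ and $K_{\ell\mu}$ are central in $A$. They generate a subalgebra $Z$, which is a polynomial ring in the $E_\alpha^\ell$ over the group algebra $\C[\ell X]$, and $A$ is free of finite rank over $Z$. If $a,b \in A_\sO$ reduce to elements of $Z$, then so does $[a,b]/(q-\zeta)$.

\item[(Q3)] For each $\varphi \in \C[T]^W$, there is a central element of $A_\sO$ of degree zero whose image $z_\varphi \in A$ satisfies $\pi(z_\varphi)(\sigma) = \varphi(\sigma^2\zeta^{2\rho})$ for all $\sigma \in T$. (This is the Harish-Chandra isomorphism; see also \cite{T}.)
\end{enumerate}

Let $\fa \subset Z$ be the ideal generated by the $E_\alpha^\ell$ and the $K_{\ell\mu}-1$ with $\mu \in Q$. The $E_\alpha$ and the $K_\mu$ with $\mu \in Q$ generate a copy of $\uzg$ in $A/\fa A$, and the PBW basis gives
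\begin{equation} \label{eq:crossed}
A/\fa A = \bigoplus_{\mu \in X/Q} \uzg K_\mu .
\end{equation}

Write $\lambda \in X^+$ as $\lambda_0 + \ell\lambda_1$ with $\lambda_0$ restricted. Then $\Phi_\lambda = \Phi_{\lambda_0}$. By Lusztig's tensor product theorem, $L_\zeta(\lambda)$ restricts to a direct sum of copies of the irreducible $\uzg$-module $L_\zeta(\lambda_0)$ \cite[Chapter H]{Jan1}. It is therefore enough to consider $L = L_\zeta(\lambda)$ with $\lambda$ restricted.

Choose $\tau \in T$ with $\tau(\mu) = \zeta^{\ip{\lambda,\mu}}$ for all $\mu \in Q$. For $\beta \in Q$ and $\mu \in X$, let $K_\mu$ act on the $(\lambda+\beta)$-weight space of $L$ by $\tau(\mu)\zeta^{\ip{\mu,\beta}}$, and take the degree of this weight space to be the height of $\beta$. This extends the action of $\uzg$ to an action of $A$, and (A1)--(A3) hold. The annihilator $\fm$ of $L$ in $Z$ contains $\fa$, and the $E_\alpha^\ell$ are linearly independent in $\fm/\fm^2$.

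\begin{lem} \label{lem:compare}
If $N$ is a finite-dimensional $A/\fm A$-module, then $r(\Ext^\bullet_{A/\fm A}(L,N)) \leq \dim \sV_{\uzg}(L)$.
\end{lem}

\begin{proof}
Since $Z/\fa \cong \C[X/Q]$ is semisimple, $A/\fm A$ is a direct factor of $A/\fa A$. By \eqref{eq:crossed}, a projective resolution $P$ of $L$ over $A/\fm A$ is also one over $\uzg$. The finite group $X/Q$ acts on $\Hom_{\uzg}(P,N)$ through conjugation by the $K_\mu$, with fixed points $\Hom_A(P,N)$. So $\Ext^\bullet_{A/\fm A}(L,N)$ is a direct summand of $\Ext^\bullet_{\uzg}(L,N)$. The latter is a finitely generated $\C[\sN]$-module \cite[Theorem 1.2.4]{BNPP}. It is supported in $\sV_{\uzg}(L)$, because $\C[\sN]$ acts on it through $\Ext^\bullet_{\uzg}(L,L)$.
\end{proof}

The upper bound is the following result of Ostrik.

\begin{thm}[{\cite[\S5]{Ost}}] \label{thm:ostrik}
If $\lambda \in X^+$ and $\Phi_\lambda$ is $W$-conjugate to $\Phi_J$, then $\sV_{\uzg}(L_\zeta(\lambda)) \subseteq G \cdot \fu_J$.
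\end{thm}

We can now give the new proof of \cite[Theorem 3.3]{DNP}.

\begin{thm} \label{thm:main}
If $\lambda \in X^+$, $w \in W$ and $J \subseteq \Pi$ satisfy $w(\Phi_\lambda) = \Phi_J$, then
\[
\sV_{\uzg}(L_\zeta(\lambda)) = G \cdot \fu_J .
\]
\end{thm}

\begin{proof}
Assume, as above, that $\lambda$ is restricted. Since $G\cdot\fu_J$ is irreducible of dimension at most $\abs{\Phi\setminus\Phi_\lambda}$, Theorem \ref{thm:ostrik} reduces us to proving $\dim \sV_{\uzg}(L) \geq \abs{\Phi\setminus\Phi_\lambda}$. We may suppose that $\Phi_\lambda \neq \Phi$. By Theorem \ref{thm:bound} and Lemma \ref{lem:compare}, it suffices to find a central element $z$ with $zL=0$ and $\dim\Yb(z) \geq \abs{\Phi\setminus\Phi_\lambda}$.

We first construct $z$ and one element of $Y(z)$. Choose $\nu \in Q$ such that the roots orthogonal to $\nu$ are exactly those in $\Phi_\lambda$. (Sum the fundamental weights indexed by $\Pi\setminus J$, apply $w^{-1}$, and take a positive multiple.) Put $t = \tau^2\zeta^{2\rho}$. For a root $\alpha$,
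\[
t(\alpha) = \zeta^{\ip{\alpha,\alpha}\ip{\lambda+\rho,\alpha^\vee}},
\]
which is $1$ if and only if $\alpha \in \Phi_\lambda$. The stabilizer $W_t$ is generated by the reflections in these roots. Indeed, $t$ has finite order, so it lies in the compact torus $\E/\Z\Phi^\vee \subset T$, and the stabilizer of a point of $\E$ in $\Z\Phi^\vee \rtimes W$ is generated by reflections \cite[Chapter V, \S3.3]{Bo}. Thus $W_t$ fixes $\nu$, and hence the function $\psi = K_{\ell\nu}-1$. By Lemma \ref{lem:invariants} there exists $\varphi \in \C[T]^W$ with $\varphi-\psi \in \fn_t^2$. Moreover $\varphi \neq \psi$, since $\nu$ is nonzero and so is not fixed by $W$. Set
\[
z = z_\varphi, \qquad g = 1 - K_{2\ell\nu} \in \fm .
\]
By (Q3), $\pi(z+g)$ is the pullback of $\varphi-\psi$ along the surjection $\sigma \mapsto \sigma^2\zeta^{2\rho}$, which sends $\tau$ to $t$. It is therefore a nonzero element of $\fn_\tau^2$. Lemma \ref{lem:singular} gives $zL=0$ and $g \in Y(z)$.

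Next we move $g$ by admissible automorphisms. For $\alpha \in \Phi$, the commutator with $E_\alpha^\ell/(q-\zeta)$ preserves $A_\sO$, because $E_\alpha^\ell$ is central modulo $q-\zeta$. It induces a derivation $\partial_\alpha$ of $A$. We have $\partial_\alpha(Z) \subseteq Z$ by (Q2), and $\partial_\alpha(z)=0$ by (Q3). From $[E_\alpha^\ell,K_\mu] = (1-q^{\ell\ip{\mu,\alpha}})E_\alpha^\ell K_\mu$ we get
\begin{equation} \label{eq:derivative}
\partial_\alpha(K_\mu) = -\ell\zeta^{-1}\ip{\mu,\alpha}\,E_\alpha^\ell K_\mu .
\end{equation}
The element $E_\alpha^\ell/(q-\zeta)$ is an $\sO$-multiple of the divided power $E_\alpha^{(\ell)}$. So it specializes to an element of $\Uzg$, and acts on $L$ by an operator $e_\alpha$ of weight $\ell\alpha$. Writing $a_L$ for the action of $a \in A$ on $L$, we have
\begin{equation} \label{eq:inner}
\partial_\alpha(a)_L = [e_\alpha,a_L].
\end{equation}
It is enough to check this on generators. For a root vector it holds already in $\Uzg$, and for $a = K_\mu$ both sides are zero.

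By \eqref{eq:inner}, $\partial_\alpha$ preserves the annihilator of $L$, and hence $\fm$. It therefore acts on each of the finite-dimensional algebras $A/\fm^jA$, and for $c \in \C$ the exponential $\exp(c\,\partial_\alpha)$ is an automorphism of their inverse limit $\hA$. This automorphism fixes $z$ and preserves $\hfm$. By \eqref{eq:inner}, it changes the action on $L$ by conjugation with $\exp(c\,e_\alpha)$. So it is admissible.

Fix an order on $\Phi\setminus\Phi_\lambda$. We obtain a holomorphic map
\[
\C^{\Phi\setminus\Phi_\lambda} \longrightarrow \fm/\fm^2, \qquad
(c_\alpha) \longmapsto \Bigl(\prod_\alpha \exp(c_\alpha\partial_\alpha)\Bigr)(g),
\]
with image in $\Yb(z)$. By \eqref{eq:derivative}, its partial derivatives at the origin are
\[
\partial_\alpha(g) \equiv 2\ell^2\zeta^{-1}\ip{\nu,\alpha}\,E_\alpha^\ell \pmod{\fm^2}, \qquad \alpha \in \Phi\setminus\Phi_\lambda .
\]
These are linearly independent by the choice of $\nu$. Hence $\dim\Yb(z) \geq \abs{\Phi\setminus\Phi_\lambda}$.
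\end{proof}

\section{The modular case} \label{section:modular}

Now let $G$ be a simple, simply-connected algebraic group over an algebraically closed field $k$ whose characteristic $p>0$ is good for $\Phi$. Let $\g$ be its Lie algebra, $\ug$ the restricted enveloping algebra, and $L(\lambda)$ the irreducible $G$-module of highest weight $\lambda$. Define $\Phi_\lambda$ with $p$ in place of $\ell$; it is again $W$-conjugate to some $\Phi_J$. Support varieties over $\ug$ are identified with closed subsets of $\{x \in \g : x^{[p]}=0\}$, compatibly with restriction to restricted subalgebras \cite{FP,SFB}. The role of Theorem \ref{thm:ostrik} is played by the inclusion
\begin{equation} \label{eq:NPV}
\sV_{\ug}(L(\lambda)) \subseteq G\cdot\fu_J
\end{equation}
of Nakano, Parshall and Vella \cite[Theorem 6.2.1 and Proposition 7.4.1]{NPV}.

\begin{thm} \label{thm:modular}
Let $p$ be good for $G$. If $\lambda \in X^+$ and $\Phi_\lambda$ is $W$-conjugate to $\Phi_J$, then
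\[
\sV_{\ug}(L(\lambda)) = G\cdot\fu_J .
\]
\end{thm}

\begin{proof}
By \eqref{eq:NPV}, it suffices to show that the left side has dimension at least $\abs{\Phi\setminus\Phi_\lambda}$. We may assume that $\Phi_\lambda \neq \Phi$. By the theorems of Steinberg and Curtis, we may also assume that $\lambda$ is restricted, so that $L = L(\lambda)$ is irreducible over $\g$.

In type $A$, replace $SL_n$ by $GL_n$, extend $L$ to $GL_n$, and take $\rho = (n-1,\ldots,1,0)$. The support variety does not change, since nilpotent matrices have trace zero. In every type, $\g$ now carries a nondegenerate $G$-invariant symmetric form $(\cdot,\cdot)$ defined over $\F_p$. For $GL_n$ this is the trace form. Otherwise it is the reduction of the normalized invariant form on a Chevalley lattice, whose discriminant involves only bad primes.

Let $A = U(\g)$, and let $Z$ be the subalgebra generated by the elements $x^p-x^{[p]}$. Let $\fh$ be the Lie algebra of the maximal torus. With the grading by height, (A1)--(A3) hold, where $\Sigma = \fh^*$ and $\tau$ is the differential of $\lambda$. Also $A/\fm A = \ug$. The projection $\pi$ maps the central subalgebra $A^G$ onto the invariants in $k[\fh^*]$ for the dot action of $W$ \cite[\S9]{Jan2}.

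Let $\eta \in \fh$ correspond to $\lambda+\rho$ under the form. Since $\eta$ is defined over $\F_p$, we have $\eta^{[p]} = \eta$. For root vectors $x_{\pm\alpha}$ in a Chevalley basis,
\[
\alpha(\eta)\,(x_\alpha,x_{-\alpha}) = (\eta,[x_\alpha,x_{-\alpha}]) = \ip{\lambda+\rho,\alpha^\vee} \quad \text{in } k.
\]
Thus $\alpha(\eta)=0$ exactly when $\alpha \in \Phi_\lambda$. In particular, $\eta$ is not fixed by all of $W$. Its stabilizer is the stabilizer $W_\tau$ of $\tau$ for the dot action.

Put $g = \eta^p-\eta \in \fm$. As a function on $\fh^*$, $g$ is invariant under translation by integral weights, so the dot action of $w \in W$ carries it to $(w\eta)^p - w\eta$. Hence $g$ is fixed by $W_\tau$ but not by $W$. Lemma \ref{lem:invariants}, applied to $-g$, provides $z \in A^G$ with $0 \neq \pi(z+g) \in \fn_\tau^2$. By Lemma \ref{lem:singular}, $zL=0$ and $g \in Y(z)$.

The group $G$ acts on $\hA$ by admissible automorphisms, so $Y(z)$ contains $x^p-x^{[p]}$ for every $x \in G\cdot\eta$. The map $x \mapsto x^p-x^{[p]}$ is a $p$-semilinear bijection $\g \to \fm/\fm^2$, and so preserves dimensions. Therefore
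\[
\dim\Yb(z) \geq \dim G\cdot\eta \geq \dim\,[\g,\eta] = \abs{\Phi\setminus\Phi_\lambda}.
\]
For any finite-dimensional $N$, the module $\Ext^\bullet_{\ug}(L,N)$ is finitely generated over $\opH^{2\bullet}(\ug,k)$ and is supported in $\sV_{\ug}(L)$ \cite{FP}. Theorem \ref{thm:bound} now gives the required inequality.
\end{proof}

\begin{rem}
The last proof shows why a Richardson orbit should appear. The support of the module $\opH(C)$ in Theorem \ref{thm:bound} contains the cone over the semisimple orbit $G\cdot\eta$, and setting $x_0=0$ passes to the asymptotic cone of that orbit. In characteristic zero, Borho and Kraft \cite{BK} showed that the asymptotic cone of a semisimple orbit with centralizer of type $J$ is $G\cdot\fu_J$. Their result is not used above, since only the dimension is needed.
\end{rem}

\end{document}
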